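\documentclass[12pt]{article}

\usepackage{amsfonts,amsmath,amsthm,amssymb,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Fourier decay and lattice point discrepancy without curvature hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $D\subset\R^{n+1}$ be a bounded open set with smooth boundary whose surface measure has Fourier transform $O(|\xi|^{-\gamma})$. The classical bound for the lattice point discrepancy of $sD$ is $O(s^{n-\gamma/(n+1-\gamma)})$, and its saving over $s^n$ disappears as the dimension grows. We obtain savings that do not depend on the dimension. The discrepancy is $O(s^{n-\gamma+\epsilon})$ if $\gamma\le 1/3$, it is $O(s^{n-\gamma/(1+\gamma)+\epsilon})$ for every $\gamma$, and it is $O(s^{n-1})$ once $\gamma$ exceeds an absolute constant. The first and third exponents are best possible. In mean square over translations we get the sharp exponent $n-\gamma$ for every $\gamma$. For real analytic domains with $n\ge2$, this gives the optimal discrepancy exponent throughout the range in which Greenblatt found the optimal Fourier decay.
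\end{abstract}

\section{Background and Statements of Results}

\subsection{Preliminaries}

Throughout, $D$ is a bounded open subset of $\R^{n+1}$, $n\ge1$, which near each boundary point is the region on one side of the graph of a $C^\infty$ function. Nothing is assumed about convexity or curvature. We write $\mu$ for surface measure on $\partial D$ and $m$ for Lebesgue measure, and we put $e(t)=e^{2\pi it}$ and $\hat u(\xi)=\int u(x)e(-\xi\cdot x)\,dx$. Our only hypothesis is that for some $\gamma>0$,
\[|\hat\mu(\xi)|\le C(1+|\xi|)^{-\gamma}. \tag{1.1}\]
Since $\widehat{\phi\mu}=\hat\phi*\hat\mu$, this estimate is inherited by $\phi\mu$ for every $\phi\in C_c^\infty(\R^{n+1})$. If $\nu$ is the outward unit normal, then $\nabla\chi_D=-\nu\mu$ and $\mu=-\nu\cdot\nabla\chi_D$. Hence $(1.1)$ is equivalent to
\[|\widehat{\chi_D}(\xi)|\le C(1+|\xi|)^{-1-\gamma}. \tag{1.2}\]

For $s\ge2$, a rotation $R$ and a point $z\in\R^{n+1}$, define
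\[E(s,R,z)=\#\big(\Z^{n+1}\cap(z+sR\bar D)\big)-s^{n+1}m(D),\qquad \Delta(s)=\sup_{R,z}|E(s,R,z)|. \tag{1.3}\]
The usual lattice point discrepancy is the case where $R$ is the identity and $z=0$. The trivial bound is $\Delta(s)=O(s^n)$. The function $E$ is periodic in $z$, and Parseval's identity gives
\[\int_{[0,1]^{n+1}}|E(s,R,z)|^2\,dz=s^{2n+2}\sum_{k\in\Z^{n+1}\setminus\{0\}}|\widehat{\chi_{RD}}(sk)|^2. \tag{1.4}\]
Write $\Delta_2(s)$ for the supremum over $R$ of the square root of $(1.4)$. Keeping a single term with $|k|=1$, we see that
\[\Delta(s)\ge\Delta_2(s)\ge s^{n+1}\sup_{|\xi|=s}|\widehat{\chi_D}(\xi)|. \tag{1.5}\]
So a bound $O(s^{n-\gamma})$ for $\Delta$ or $\Delta_2$ forces $(1.1)$. This paper is about the converse.

\subsection{Lattice point discrepancy}

The standard way to use $(1.2)$ is to smooth $\chi_D$, apply Poisson summation, and estimate each term separately. This gives a discrepancy of size
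\[O\big(s^{\,n-\frac{\gamma}{n+1-\gamma}}\big). \tag{1.6}\]
When the Gaussian curvature does not vanish one has $\gamma=n/2$, and $(1.6)$ is Hlawka's theorem [Hl]. For degenerate boundaries, $(1.6)$ is the bound used by Greenblatt [G1] [G2]. It treats every frequency as if it were the worst one. Our main theorem shows that this is wasteful for every smooth domain.

\begin{theorem}
Suppose $(1.1)$ holds, and let $\epsilon>0$.
\begin{enumerate}
\item If $\gamma\le\frac13$, then $\Delta(s)=O(s^{n-\gamma+\epsilon})$.
\item For every $\gamma$, one has $\Delta(s)=O(s^{n-\frac{\gamma}{1+\gamma}+\epsilon})$.
\item If $\gamma\ge500$, then $\Delta(s)=O(s^{n-1})$.
\end{enumerate}
\end{theorem}

By $(1.5)$, part 1 is sharp up to the $\epsilon$ for each individual domain whose best Fourier decay exponent is at most $\frac13$. For such domains the order of $\Delta(s)$ is determined by Fourier decay alone. The exponent in part 3 cannot be lowered however large $\gamma$ is. Indeed, a ball satisfies $(1.1)$ with $\gamma=n/2$, and for $n\ge4$ its counting function has jumps of order $s^{n-1}$.

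We do not determine the best exponent for $\frac13<\gamma<500$. Extending part 1 to $\gamma=\frac12$ would solve the Gauss circle problem. The number $500$ has not been optimized; what matters is that it does not depend on $n$ or on $D$. In mean square there is no gap at all.

\begin{theorem}
If $(1.1)$ holds for some $\gamma>0$, then $\Delta_2(s)=O(s^{n-\gamma+\epsilon})$ for every $\epsilon>0$.
\end{theorem}

Together with $(1.5)$, this determines the growth exponent of $\Delta_2$ for every smooth domain. Inserting $(1.2)$ directly into $(1.4)$ gives a convergent series only when $\gamma>\frac{n-1}2$.

We now describe earlier work. For planar domains of finite type, part 1 of Theorem 1.1 is essentially due to Colin de Verdi\`ere [CdV]. In higher dimensions, sharp results in the presence of flat points have relied on special structure. Randol [R] found the exact order of the discrepancy for $\{\sum x_i^k\le1\}$ when $k>n+2$ is even, and related domains are treated in [Kr] and [Gu2]. For convex domains of finite type, Iosevich, Sawyer and Seeger [ISaSe] separated the contribution of the flat points from the rest. Averages over translations go back to Kendall [Ke], and convex bodies with isolated flat points are studied from this viewpoint in [BCGGT]. For general smooth domains satisfying $(1.1)$, we know of no earlier bound better than $(1.6)$.

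The bound $O(s^{n-1})$ was proved for ellipsoids by Bentkus and G\"otze [BeGo] when $n\ge8$, and by G\"otze [Go] when $n\ge4$. For convex bodies with nonvanishing curvature, M\"uller [Mu] and Guo [Gu1] improved Hlawka's exponent to about $n-1+\frac1n$, and $O(s^{n-1})$ is conjectured in [Gu1] for $n\ge4$. For those bodies part 2 only recovers Hlawka's exponent, and part 3 applies when $n\ge1000$. We have not tried to lower the dimension in this special case. The point of part 3 is that the curvature may vanish, to high order and on complicated sets.

\subsection{Real analytic domains}

Suppose $\partial D$ is real analytic. For $x\in\partial D$, let $g_x$ be the supremum of the $h$ for which the distance to the tangent plane at $x$, raised to the power $-h$, is $\mu$-integrable near $x$. Let $g=\inf_x g_x$. Theorem 1.3 of [G1] gives $(1.1)$ for every $\gamma<\min(g,\frac1{n+1})$. Theorem 1.2 of [G1] shows that if $g<1$, then $(1.2)$ fails for every $\gamma>g$. The discrepancy exponents deduced there are $n-\frac g{n+1-g}$ for $g\le\frac1{n+1}$ and $n-\frac1{n^2+2n}$ otherwise. Using part 1 of Theorem 1.1 and $(1.5)$ in place of $(1.6)$, we get the following.

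\begin{corollary}
Suppose $n\ge2$ and $\partial D$ is real analytic, and let $\epsilon>0$.
\begin{enumerate}
\item If $g\le\frac1{n+1}$, then $\Delta(s)=O(s^{n-g+\epsilon})$, and the exponent $n-g$ cannot be lowered.
\item If $g>\frac1{n+1}$, then $\Delta(s)=O(s^{n-\frac1{n+1}+\epsilon})$.
\end{enumerate}
\end{corollary}

\noindent{\bf Example 1.}

Let $D$ be convex, and suppose every tangent line has order of contact at most $k$ with $\partial D$. By the theorem of Bruna, Nagel and Wainger [BrNaW], $(1.1)$ holds with $\gamma=n/k$. The saving in $(1.6)$ is then less than $\frac1{k-1}$ in every dimension. Theorem 1.1 gives the saving $\frac n{n+k}-\epsilon$, and it gives $\Delta(s)=O(s^{n-1})$ as soon as $n\ge500k$.

\medskip
\noindent{\bf Example 2.}

Let $n\ge2$ and $D=\{\sum x_i^k<1\}$, with $k\ge3n$ even. Then $\gamma=n/k\le\frac13$, and by [R] the discrepancy of $sD$ is not $o(s^{n-n/k})$. So part 1 of Theorem 1.1 is sharp even if rotations and translations are not allowed.

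\subsection{Exponential sums}

Let $f$ and $w$ be real-valued functions in $C_c^\infty(\R^n)$, and put
\[I(\xi,\lambda)=\int_{\R^n}w(y)\,e(\lambda f(y)-\xi\cdot y)\,dy. \tag{1.7}\]
Poisson summation turns an exponential sum with phase $\lambda f(x/s)$ into a sum of $I(\xi,\lambda)$ over $\xi\in s\Z^n$. The following theorem estimates such sums with no assumption on the Hessian of $f$. It is used in every part of Theorems 1.1 and 1.2.

\begin{theorem}
Suppose $|I(\xi,\lambda)|\le C_0(1+|\lambda|)^{-\gamma}$ for all $\xi\in\R^n$ and $\lambda\in\R$. Let $q\in\{1,2\}$, $\epsilon>0$ and $s,\lambda\ge1$. Let $X\subset\R^n$ be a cube with sides parallel to the axes and of length $\ell\le C_0\lambda$. Then
\[\sum_{k\in\Z^n,\ sk\in X}|I(sk,\lambda)|^q\le C\lambda^\epsilon\sum_{j=0}^n\min\Big((\ell/s)^j\lambda^{-q\gamma},\ s^{-j}\ell^{\,j(1-q/2)}\Big). \tag{1.8}\]
The constant $C$ depends only on $n,\gamma,\epsilon,C_0$, the diameter of the support of $w$, and bounds for finitely many derivatives of $f$ and $w$.
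\end{theorem}

\noindent{\bf Some motivation behind the proofs.}

Suppose the set where $|I(\cdot,\lambda)|$ is large had bounded complexity. If it contained many points of $s\Z^n$, then by Davenport's principle [Da] (see also [BaWi]) it would have a large projection onto some $j$-dimensional coordinate subspace. Plancherel's theorem in those $j$ variables limits the size of such a projection, and this is the source of $(1.8)$. In fact $|I|$ oscillates, so we replace it by a majorant that is definable in an o-minimal structure. The majorant is a variant of the one in the stationary set method of Basu, Guo, Zhang and Zorin-Kranich [BGZZ]. Theirs is the volume of a slab, which cannot detect decay faster than $\lambda^{-1}$. We use a kernel with many vanishing moments instead.

Part 3 of Theorem 1.1 needs cancellation that Poisson summation does not see. We split the surface according to the approximate rank of the Hessian. Where the rank is small, Yomdin's quantitative Sard theorem [Y] confines the normals to a few small balls, and Theorem 1.4 applies. Where the rank is large, we approximate the phase by quadratic polynomials on boxes, in the tradition of [BoIw], and use a version of the multiplicative inequality of Bentkus and G\"otze [BeGo]. The boxes are stretched along a subspace on which the cubic Taylor term vanishes. The curvatures along this subspace may be small, which causes a loss. We recover the loss by stretching the boxes along a second subspace on which the curvatures are smaller still.

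Below, $C$ and $c$ denote positive constants that may change from line to line.

\section{The proof of Theorem 1.4.}

\subsection{Preliminary lemmas.}

A set or function will be called definable if it is definable in the structure $\R_{\rm an,exp}$. We need only the following facts.

\begin{itemize}
\item[(D1)] Semialgebraic sets are definable. Definable sets are Borel, and they are closed under Boolean operations, products and coordinate projections. In particular, partial derivatives of definable functions, and suprema over some of the variables, are definable.
\item[(D2)] If $Y\subset\R^p\times\R$ is definable, there is an $N$ such that every fiber $\{t:(u,t)\in Y\}$ is a union of at most $N$ intervals. Points count as intervals. See [DrMi] and Chapter 3 of [Dr].
\item[(D3)] If $F(u,y)$ is semialgebraic and is integrable in $y$ for each $u$, then $\int F(u,y)\,dy$ is a definable function of $u$. See [CoLR] and [ClMi].
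\end{itemize}

For $J\subset\{1,\dots,n\}$, let $\xi_J$ denote the coordinates of $\xi$ with indices in $J$. For a function $M\ge0$ on $\R^n$, let $M_J(\xi_J)$ be the supremum of $M$ over the remaining coordinates. When $J$ is empty, $\int M_J\,d\xi_J$ means $\sup M$. The first lemma is a form of Davenport's principle [Da].

\begin{lemma}
Let $M\ge0$ be a bounded definable function on $\R^n$ with bounded support. Suppose that for all nonempty $J$ and all $u>0$, the set $\{M_J>u\}$ meets each line parallel to a coordinate axis in at most $N$ intervals. Then for $s>0$,
\[\sum_{k\in\Z^n}M(sk)\le\sum_JN^{n-|J|}s^{-|J|}\int M_J\,d\xi_J. \tag{2.1}\]
\end{lemma}

\begin{proof}
If $n=1$, the set $\{M>u\}$ contains at most $s^{-1}m(\{M>u\})+N$ points of $s\Z$, and it is empty for $u\ge\sup M$. Integrating in $u$ gives $(2.1)$. If $n>1$, the one-dimensional case gives
\[\sum_{k_n}M(sk',sk_n)\le s^{-1}\int M(sk',\xi_n)\,d\xi_n+N\sup_{\xi_n}M(sk',\xi_n).\]
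Sum over $k'\in\Z^{n-1}$, and apply the induction hypothesis to $M(\cdot,\xi_n)$ and to $\sup_{\xi_n}M(\cdot,\xi_n)$.
\end{proof}

Let $\beta(y)=\prod_{i=1}^n\max(0,1-|y_i|)$. This function is semialgebraic, its integer translates sum to $1$, and $\|\hat\beta\|_1=1$.

\begin{lemma}
Fix integers $K\ge1$ and $r\ge3$. Let $F$ and $W$ be real polynomials on $\R^n$ of degree at most $K$, let $\delta>0$ and $p\in\R^n$, and put
\[\tilde I(\xi,\lambda)=\int\beta(y/\delta-p)\,W(y)\,e(\lambda F(y)-\xi\cdot y)\,dy.\]
For each $\lambda$ and each cube $X$ there is a function $M$, vanishing outside $X$, which satisfies the hypotheses of Lemma 2.1 and
\[c\,|\tilde I(\xi,\lambda)|\le M(\xi)\le C\int_\R\min(|\tau|^r,|\tau|^{-r})\,|\tilde I(\tau\xi,\tau\lambda)|\,d\tau\qquad(\xi\in X). \tag{2.2}\]
The constants $N$, $c$ and $C$ depend only on $n$, $K$ and $r$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the $r$th derivative of the $2r$-fold convolution of $\chi_{[-1/4,1/4]}$ with itself. It is a compactly supported, piecewise polynomial $C^1$ function, and
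\[\hat\kappa(\tau)=(2\pi i\tau)^r\Big(\frac{\sin(\pi\tau/2)}{\pi\tau}\Big)^{2r}.\]
Thus $\hat\kappa(1)\ne0$ and $|\hat\kappa(\tau)|\le C\min(|\tau|^r,|\tau|^{-r})$. Define
\[G(t,\xi)=\int\beta(y/\delta-p)\,W(y)\,\kappa(\lambda F(y)-\xi\cdot y-t)\,dy,\qquad M(\xi)=\chi_X(\xi)\sup_t|G(t,\xi)|.\]
By (D3), $G$ is definable as a function of $t,\xi,\lambda,\delta,p$ and the coefficients of $F$ and $W$ together. By (D1), the same is true of $\partial_tG$, $M$ and each $M_J$, with the vertices of $X$ as further parameters. So (D2) provides an $N=N(n,K,r)$ for which the hypotheses of Lemma 2.1 hold, and for which $\{t:\partial_tG(t,\xi)>0\}$ is always a union of at most $N$ intervals.

Let $\xi\in X$. The function $G(\cdot,\xi)$ is $C^1$ and compactly supported, and it increases by at most $2M(\xi)$ on each of these intervals. Hence $\int|\partial_tG|\,dt\le4NM(\xi)$. By Fubini's theorem and an integration by parts,
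\[|\hat\kappa(1)\tilde I(\xi,\lambda)|=\Big|\int e(t)G(t,\xi)\,dt\Big|\le\frac{4N}{2\pi}M(\xi).\]
This is the first inequality in $(2.2)$. The second follows from Fourier inversion for $\kappa$, which gives $G(t,\xi)=\int\hat\kappa(\tau)e(-\tau t)\tilde I(\tau\xi,\tau\lambda)\,d\tau$.
\end{proof}

\subsection{The proof of Theorem 1.4.}

Let $\delta=\lambda^{-\epsilon/(2n)}$. For $p\in\Z^n$, let $I_p$ be the integral $(1.7)$ with $w(y)$ replaced by $\beta(y/\delta-p)w(y)$. Then $I=\sum_pI_p$, and there are $O(\delta^{-n})$ nonzero terms. Since $\delta^{-nq}\le\lambda^\epsilon$, it suffices to prove $(1.8)$ for each $I_p$, without the factor $\lambda^\epsilon$. The function $I_p(\cdot,\lambda')$ is the convolution of $I(\cdot,\lambda')$ with a function of $L^1$ norm $1$. Therefore
\[|I_p(\xi,\lambda')|\le C_0(1+|\lambda'|)^{-\gamma}\qquad(\xi\in\R^n,\ \lambda'\in\R). \tag{2.3}\]

Choose $K=K(n,\gamma,\epsilon)$ so that $\delta^{K+1}\le\lambda^{-n-\gamma-1}$. Let $F$ and $W$ be the Taylor polynomials of degree $K$ of $f$ and $w$ at $\delta p$, and define $\tilde I$ as in Lemma 2.2. By Taylor's theorem,
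\[|I_p(\xi,\lambda')-\tilde I(\xi,\lambda')|\le C(1+|\lambda'|)\lambda^{-n-\gamma-1}\qquad(\xi\in\R^n,\ \lambda'\in\R). \tag{2.4}\]
The cube $X$ contains $O(\lambda^n)$ points of $s\Z^n$. So the error in $(2.4)$, with $\lambda'=\lambda$, contributes $O(\lambda^{-q\gamma})$ to our sum. This is the size of the term $j=0$ in $(1.8)$, and we may replace $I_p$ by $\tilde I$.

Fix an integer $r>n+\gamma+2$, and let $M$ be given by Lemma 2.2. From $(2.2)$, $(2.3)$ and $(2.4)$ we get
\[\sup M\le C\lambda^{-\gamma}. \tag{2.5}\]
Next, $\tilde I(\cdot,\lambda')$ is the Fourier transform of a function $v$ which is bounded by $C$ and supported in a cube of side $2$. Let $J$ be nonempty, with complement $J'$. Then
\[\sup_{\xi_{J'}}|\tilde I(\xi,\lambda')|\le\int\Big|\int v(y)e(-\xi_J\cdot y_J)\,dy_J\Big|\,dy_{J'}.\]
By Minkowski's inequality and Plancherel's theorem, the right-hand side has norm at most $C$ in $L^2(d\xi_J)$, uniformly in $\lambda'$. Inserting this into $(2.2)$ gives
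\[\|M_J\|_{L^2(d\xi_J)}\le C\int\min(|\tau|^r,|\tau|^{-r})\,|\tau|^{-|J|/2}\,d\tau\le C. \tag{2.6}\]
If $|J|=j$, then $M_J$ is supported in a cube of volume $\ell^j$. So $(2.5)$, $(2.6)$ and H\"older's inequality give
\[\int M_J^q\,d\xi_J\le C\min\big(\ell^j\lambda^{-q\gamma},\ \ell^{\,j(1-q/2)}\big).\]
By $(2.5)$ this also holds when $J$ is empty. We now apply Lemma 2.1 to $M^q$, which has the same superlevel sets as $M$, and use $|\tilde I|\le CM$ on $X$. This gives $(1.8)$. \qed

\section{The proof of parts 1 and 2 of Theorem 1.1, and of Theorem 1.2.}

\subsection{Reduction to exponential sums.}

Fix $R$, and replace $D$ by $RD$. Choose nonnegative functions $\phi_0,\phi_1,\dots,\phi_d\in C_c^\infty(\R^{n+1})$ whose sum is $1$ on $\bar D$, as follows. The function $\phi_0$ is supported in $D$. Each of the others is supported in a ball in which, after permuting and reflecting the coordinates, $\bar D$ is the region $x_{n+1}\le f(x_1,\dots,x_n)$ for some $f\in C_c^\infty(\R^n)$. We obtain these functions by rotating one sufficiently fine partition of unity for the original domain. Then $d$, the sizes of the supports, and the bounds for the derivatives of $\phi_i$ and $f$ are independent of $R$. All constants below are therefore independent of $R$ and $z$.

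Insert this partition of unity, translated by $z$ and dilated by $s$, into both terms of $E(s,R,z)$. By Poisson summation, $\phi_0$ contributes $O(1)$. Let $\phi$ be one of the other functions, and put
\[z=(z',z_{n+1}),\qquad\Gamma=\Z^n-z',\qquad w(y)=\phi(y,f(y)),\qquad F(x)=z_{n+1}+sf(x/s).\]
Let $\psi(t)=t-\lfloor t\rfloor-\frac12$. For $x\in\Gamma$, Euler's summation formula gives
\[\sum_{j\le F(x)}\phi\Big(\frac xs,\frac{j-z_{n+1}}s\Big)=s\int_{-\infty}^{f(x/s)}\phi\Big(\frac xs,t\Big)\,dt-w(x/s)\psi(F(x))+O(s^{-1}).\]
Here the remainder has been integrated by parts once, using the fact that $\psi$ has a bounded antiderivative. Only $O(s^n)$ points $x$ contribute. The integral is a smooth compactly supported function of $x/s$, so by Poisson summation the first term on the right sums to $s^{n+1}\int_D\phi+O(1)$. Thus $\phi$ contributes
\[-\sum_{x\in\Gamma}w(x/s)\psi(F(x))+O(s^{n-1}). \tag{3.1}\]

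By a theorem of Vaaler [V], for each integer $H\ge1$ there are coefficients with $|a_h|\le|h|^{-1}$ and $|b_h|\le H^{-1}$ such that
\[\Big|\psi(t)-\sum_{1\le|h|\le H}a_he(ht)\Big|\le\sum_{|h|\le H}b_he(ht)\qquad(t\in\R).\]
Since $w\ge0$, it follows that for $H\le s$ the absolute value of $(3.1)$ is at most
\[Cs^n\Big(\frac1H+\sum_{h=1}^H\frac{T(h)}h\Big),\qquad\text{where}\quad T(h)=s^{-n}\Big|\sum_{x\in\Gamma}w(x/s)\,e(hsf(x/s))\Big|. \tag{3.2}\]

\subsection{The proof of parts 1 and 2 of Theorem 1.1.}

Define $I$ by $(1.7)$. Then $I(\xi,\lambda)$ is the Fourier transform, at $(\xi,-\lambda)$, of $\mu$ multiplied by the smooth function $\phi/\sqrt{1+|\nabla f|^2}$. So $(1.1)$ gives the hypothesis of Theorem 1.4. By Poisson summation, $T(h)\le\sum_{k\in\Z^n}|I(sk,hs)|$. Let $C_1=2\sup|\nabla f|+1$. Repeated integration by parts shows that for every $N$,
\[|I(sk,hs)|\le C_N(s|k|)^{-N}\qquad\text{if }|k|>C_1|h|. \tag{3.3}\]
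To the remaining terms we apply Theorem 1.4 with $q=1$, $\lambda=hs$ and $\ell=2C_1hs$. For $1\le h\le s$ and every $\epsilon>0$, this gives
\[T(h)\le Cs^\epsilon\sum_{j=0}^n\min\Big(h^j(hs)^{-\gamma},\ (h/s)^{j/2}\Big). \tag{3.4}\]

For part 1, use the first entry of the minimum when $j=0$ and the second when $j\ge1$. Then $T(h)\le Cs^\epsilon\big((hs)^{-\gamma}+(h/s)^{1/2}\big)$. With $H=\lfloor s^{1/3}\rfloor$, the expression $(3.2)$ is at most $Cs^{n+\epsilon}(s^{-\gamma}+s^{-1/3})$, as required.

For part 2, use the first entry when $j\le2\gamma$ and the second when $j>2\gamma$. Then
\[T(h)\le Cs^\epsilon(h/s)^\gamma\qquad(1\le h\le s). \tag{3.5}\]
With $H=\lfloor s^{\gamma/(1+\gamma)}\rfloor$, the expression $(3.2)$ is at most $Cs^{n-\gamma/(1+\gamma)+\epsilon}$. \qed

\subsection{The proof of Theorem 1.2.}

Since $\nabla\chi_D=-\nu\mu$, we have $|\widehat{\chi_D}(\xi)|\le|\xi|^{-1}\sum_j|\widehat{\nu_j\mu}(\xi)|$. We insert the partition of unity of section 3.1 into $\nu_j\mu$. By $(1.4)$, it is then enough to show that
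\[\sum_{(k,h)\in\Z^{n+1}\setminus\{0\}}\frac{|I(sk,hs)|^2}{|k|^2+h^2}\le Cs^{-2\gamma+\epsilon} \tag{3.6}\]
for $0<\epsilon<1$, where $I$ is an integral of the form $(1.7)$ satisfying the hypothesis of Theorem 1.4. By $(3.3)$ we may restrict the sum to $|k|\le C_1|h|$, and by complex conjugation we may take $h\ge1$. Theorem 1.4 with $q=2$ gives
\[\sum_{|k|\le C_1h}|I(sk,hs)|^2\le C(hs)^\epsilon\sum_{j=0}^n\min\big(h^j(hs)^{-2\gamma},\ s^{-j}\big)\le C(hs)^\epsilon s^{-2\gamma}.\]
In the last step we again used the first entry for $j\le2\gamma$ and the second for $j>2\gamma$. Multiplying by $h^{-2}$ and summing gives $(3.6)$. \qed

\section{The proof of part 3 of Theorem 1.1.}

\subsection{Preliminary lemmas.}

The first lemma is a special case of Yomdin's quantitative Sard theorem [Y]; see also Chapter 9 of [YCo].

\begin{lemma}
Let $G$ be a $C^\infty$ map from a closed ball in $\R^n$ to $\R^n$, let $r\ge0$ be an integer, and let $0<\sigma<1$. Let $Z$ be the set of points at which at most $r$ singular values of the derivative of $G$ exceed $\sigma$. Then for each $k\ge2$, the set $G(Z)$ can be covered by $C\sigma^{-r-n/k}$ balls of radius $\sigma$. Here $C$ depends only on $n$, $k$, the radius of the ball, and a bound for the $C^k$ norm of $G$.
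\end{lemma}

Forms of odd degree in many variables vanish on large subspaces. This goes back to Birch [Bi]. The proof of the next lemma is the characteristic class argument used by Dol'nikov and Karasev [DoKa].

\begin{lemma}
Every symmetric trilinear form $\mathcal C$ on $\R^{46}$ vanishes on $V\times V\times V$ for some subspace $V$ of dimension $9$.
\end{lemma}

\begin{proof}
Let $v_1,\dots,v_9$ be unit vectors. The functions $\mathcal C(v_i,v_j,v_k)$ for $i\le j\le k$, and $v_i\cdot v_j$ for $i<j$, define sections of real line bundles over $(\R P^{45})^9$. The mod $2$ cohomology ring of this space is $\mathbb F_2[x_1,\dots,x_9]/(x_1^{46},\dots,x_9^{46})$. The first Stiefel--Whitney classes of the bundles are $x_i+x_j+x_k$ and $x_i+x_j$ respectively. All of these linear forms are nonzero mod $2$, so their product is a nonzero polynomial. Its degree in each variable is $(1+8+28)+8=45$, so it is also nonzero in the cohomology ring. The product is the top Stiefel--Whitney class of the direct sum of the bundles. Hence the sections have a common zero. At such a zero the $v_i$ are orthonormal, and their span is the required subspace.
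\end{proof}

The third lemma adapts the multiplicative inequality of [BeGo] to thin boxes around a subspace which need not be rational.

\begin{lemma}
Let $A$ and $Q$ be real symmetric $n\times n$ matrices, with $\|Q\|\le C_0$ and with all eigenvalues of $A$ at least $1$. Let $V$ be a subspace of dimension $r\ge1$, and suppose that for some $L,a,b>0$,
\[Av=Lv,\qquad Qv\cdot v\ge a|v|^2,\qquad|Qv|^2\le b\,Qv\cdot v\qquad(v\in V). \tag{4.1}\]
Let $x_0\in\R^n$, and let $\Gamma$ be a translate of $\Z^n$. For $i=1,2$, put
\[S_i=\sum_{x\in\Gamma}\phi_i(A^{-1}(x-x_0))\,e\Big(\frac{t_i}2\,Qx\cdot x+\xi_i\cdot x\Big), \tag{4.2}\]
where $t_i\in\R$, $\xi_i\in\R^n$, and $\phi_i$ is smooth, is supported in $\{|x|\le C_0\}$, and satisfies $\|\hat\phi_i\|_1\le C_0$. If $\theta=|t_1-t_2|$ lies in $(0,1]$, then
\[|S_1S_2|\le C(\det A)^2\Big(\theta b+\frac1{\theta aL^2}\Big)^{r/2}, \tag{4.3}\]
where $C$ depends only on $n$ and $C_0$.
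\end{lemma}

\begin{proof}
After changing $x_0$ and the $\xi_i$, we may assume $\Gamma=\Z^n$. We will use repeatedly that if an ellipsoid contains a unit ball, then the number of lattice points in it is at most $C$ times its volume. Let $B$ be the image of the unit ball under $A$, and put
\[\Lambda=a^{1/2}L,\qquad\Theta=\theta b+\frac1{\theta\Lambda^2}.\]
Since $|S_i|\le C\det A$, we may assume $\Theta\le1$. Then $\Lambda^2\ge\theta^{-1}\ge b$.

For $v\in V$ let $\|v\|=(Qv\cdot v)^{1/2}$. By $(4.1)$,
\[a^{1/2}|v|\le\|v\|\le b^{1/2}|v|,\qquad|Qv|\le b^{1/2}\|v\|. \tag{4.4}\]
For $\varrho\ge b^{1/2}$, consider the ellipsoid
\[P(\varrho)=\{v+v':\ v\in V,\ v'\in V^\perp,\ \varrho^{-2}\|v\|^2+|v'|^2\le1\}.\]
It contains the unit ball, and its volume is proportional to $\varrho^r$. Let $P=P(\Lambda)$. Then $P\subset B$.

We first reduce to a bilinear sum. Write $S_1S_2$ as a sum over $x_1$ and $x_2$, and put $x=x_1+x_2$ and $y=x_1-x_2$. Then $x\equiv y$ mod $2$, and $x$ and $y$ each lie in a translate of $CB$. With $\theta'=(t_1-t_2)/4$, the quadratic part of the phase is
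\[\frac{t_1+t_2}8\,(Qx\cdot x+Qy\cdot y)+\theta'\,Qx\cdot y.\]
Insert the indicator functions of the two translates, detect the congruence with characters mod $2$, and expand $\phi_1$ and $\phi_2$ by Fourier inversion. We find that $|S_1S_2|$ is at most $C$ times the supremum of the absolute values of the sums
\[\Sigma=\sum_{x,y\in\Z^n}\alpha_1(x)\alpha_2(y)\,e(\theta'\,Qx\cdot y),\]
where each $\alpha_i$ is bounded by $1$ and supported in a translate of $CB$. Such a translate is covered by $O(\det A/m(P))$ integer translates of $C_2P$, where $C_2=1+\sqrt n$. Translating $x$ and $y$ changes $\alpha_1$ and $\alpha_2$ only by translations and unimodular factors. So it suffices to prove that
\[|\Sigma|\le Cm(P)^2\Theta^{r/2} \tag{4.5}\]
when both $\alpha_i$ are supported in $C_2P$.

Let $P^\circ$ be the polar ellipsoid of $P$. If $\xi\in P^\circ$, then $|\xi|\le1$, and $|\xi\cdot v|\le\|v\|/\Lambda$ for all $v\in V$. Choose a Schwartz function $\omega\ge0$ such that $\omega\ge1$ on $C_2P$, $\hat\omega$ is supported in $P^\circ$, and $|\hat\omega|\le Cm(P)$. By the Cauchy--Schwarz inequality in $x$ and Poisson summation,
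\[|\Sigma|^2\le Cm(P)\sum_{y,y'\in C_2P\cap\Z^n}\Big|\sum_{x\in\Z^n}\omega(x)\,e(\theta'\,Qx\cdot(y-y'))\Big|\le Cm(P)^3\mathcal N, \tag{4.6}\]
where $\mathcal N$ is the number of pairs $(y,k)\in\Z^n\times\Z^n$ with $y\in2C_2P$ and $\theta'Qy-k\in P^\circ$.

For such a pair, $(4.4)$ shows that $k$ is within $O(1)$ of a ball of radius $C\theta b^{1/2}\Lambda$ in the $r$-dimensional subspace $QV$. So there are $O((1+\theta b^{1/2}\Lambda)^r)$ choices for $k$. Fix $k$, and let $v+v'$ be the difference of two admissible $y$, with $v\in V$ and $v'\in V^\perp$. Then $|v'|\le C$ and $\theta'Q(v+v')\in2P^\circ$. Taking the inner product with $v$ and using $(4.4)$ gives
\[\|v\|^2\le|v'\cdot Qv|+\frac{2\|v\|}{|\theta'|\Lambda}\le C\varrho\|v\|,\qquad\text{where }\varrho=b^{1/2}+\frac1{\theta\Lambda}.\]
Thus the admissible $y$ lie in a translate of $CP(\varrho)$, and there are at most $Cm(P)(\varrho/\Lambda)^r$ of them. Hence
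\[\mathcal N\le Cm(P)\Big(\theta b+\frac{2b^{1/2}}\Lambda+\frac1{\theta\Lambda^2}\Big)^r\le Cm(P)\,\Theta^r.\]
Together with $(4.6)$, this proves $(4.5)$.
\end{proof}

\subsection{The part of the surface where the rank is small.}

We may assume that $\gamma=500$ and that $s$ is large. By $(3.2)$ with $H=\lfloor s\rfloor$, we must prove that
\[\sum_{1\le h\le s}\frac{T(h)}h\le\frac Cs. \tag{4.7}\]
Put $\sigma=s^{-1/250}$. If $h\le\sigma s$, then $(3.5)$ gives $T(h)\le Cs^{\epsilon-2}$, and these terms are acceptable. From now on $\sigma s<h\le s$.

Let $Z$ be the set of $y$ in the support of $w$ at which at most $218$ eigenvalues of the Hessian $f''(y)$ exceed $\sigma$ in absolute value. Fix a nonnegative $\zeta\in C_c^\infty((-1,1)^n)$ whose integer translates sum to $1$. Let $\mathcal P$ be the set of $p\in\Z^n$ for which $\zeta(\sigma^{-1}\nabla f(y)-p)\ne0$ for some $y\in Z$. By Lemma 4.1 applied to $\nabla f$, we have $\#\mathcal P\le C\sigma^{-219}$. Write
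\[w=w_*+\sum_{p\in\mathcal P}w_p,\qquad w_p(y)=w(y)\,\zeta(\sigma^{-1}\nabla f(y)-p).\]
Then $w_*$ vanishes on $Z$, and $|\partial^\alpha w_*|\le C_\alpha\sigma^{-|\alpha|}$ for all $\alpha$. Define $T_*(h)$ and $T_p(h)$ as in $(3.2)$, with $w$ replaced by $w_*$ and $w_p$.

To estimate $T_p(h)$, we move the cutoff to the Fourier side. Let $\lambda=hs$ and $u=w\,e(\lambda f)$, so that $\hat u=I(\cdot,\lambda)$. Define $u_p$ by $\hat u_p(\xi)=\zeta(\xi/(\sigma\lambda)-p)\,I(\xi,\lambda)$. If $\check\zeta$ denotes the inverse Fourier transform of $\zeta$, then
\[u_p(y)=\int\check\zeta(v)\,e(p\cdot v)\,u\Big(y-\frac v{\sigma\lambda}\Big)\,dv. \tag{4.8}\]
By Taylor's theorem,
\[u\Big(y-\frac v{\sigma\lambda}\Big)=u(y)\,e(-\sigma^{-1}v\cdot\nabla f(y))+O\Big(\frac{(1+|v|)^2}{\sigma^2\lambda}\Big).\]
The contribution of the main term to $(4.8)$ is exactly $w_p(y)e(\lambda f(y))$. When $|y|$ is large, $u(y)=0$, and the integrand of $(4.8)$ vanishes unless $|v|\ge c\sigma\lambda|y|$. Since $\check\zeta$ decays rapidly, we conclude that
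\[|u_p(y)-w_p(y)e(\lambda f(y))|\le C(\sigma^2\lambda)^{-1}(1+|y|)^{-n-1}\qquad(y\in\R^n).\]
We sum this over $y\in s^{-1}\Gamma$ and apply Poisson summation to $u_p$. This gives
\[T_p(h)\le\frac C{\sigma^2\lambda}+\sum_{k\in\Z^n,\ sk\in X}|I(sk,\lambda)|,\]
where $X$ is a cube of side $\ell=2\sigma\lambda$. The first term is at most $C\sigma^{-3}s^{-2}=C\sigma^{497}$. By Theorem 1.4, the second is at most
\[Cs^\epsilon\sum_{j=0}^n\min\Big((\sigma h)^j(hs)^{-500},\ (\sigma h/s)^{j/2}\Big)\le Cs^\epsilon\sigma^{500}.\]
Here we used the first entry for $j\le1000$ and the second for $j>1000$, together with $\sigma h\ge1$ and $h\le s$. Therefore
\[\sum_{p\in\mathcal P}T_p(h)\le Cs^\epsilon\sigma^{278}\le Cs^{-1.1}\]
if $\epsilon$ is small. This is acceptable in $(4.7)$. It remains to prove that
\[\sum_{\sigma s<h\le s}\frac{T_*(h)}h\le\frac Cs. \tag{4.9}\]

\subsection{The part of the surface where the rank is large.}

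We cut the sum defining $T_*(h)$ into pieces in two stages. Neither stage depends on $h$.

First insert the partition of unity $\zeta(s^{-1/2}x-p)$, $p\in\Z^n$. There are $O(s^{n/2})$ values of $p$ for which $w_*(x/s)\zeta(s^{-1/2}x-p)$ is not identically zero. Fix one, and choose $x_p\in\R^n$ at which this function is nonzero. Then $x_p/s\notin Z$, so at least $219$ eigenvalues of $Q_p=f''(x_p/s)$ exceed $\sigma$ in absolute value. At least $110$ of these have the same sign. Replacing $f$ by $-f$ only conjugates the piece we are estimating, so we may assume that $Q_p$ has eigenvalues
\[\rho_1\ge\rho_2\ge\dots\ge\rho_{110}>\sigma.\]
Choose orthonormal eigenvectors for them. Let $E_1$ be the span of the first $46$, let $E_2$ be the span of the next $64$, and put $\rho=\rho_{46}$. Note that $\sigma<\rho\le C$.

Let $\mathcal C$ be the third derivative of $f$ at $x_p/s$, viewed as a symmetric trilinear form. By Lemma 4.2, there is a $9$-dimensional subspace $V_1\subset E_1$ with $\mathcal C(V_1,V_1,V_1)=0$. The requirement $\mathcal C(V_1,V_1,v)=0$ consists of $45$ linear conditions on $v$. So there is a $19$-dimensional subspace $V_2\subset E_2$ with $\mathcal C(V_1,V_1,V_2)=0$. The subspaces $V_1$ and $V_2$ are orthogonal. Let $A$ be the symmetric matrix which acts as $s^{1/2}$ on $V_1$, as $s^{1/4}$ on $V_2$, and as the identity on $(V_1\oplus V_2)^\perp$. Then
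\[\text{the cubic form } s^{-1}\mathcal C(Av,Av,Av)\text{ has bounded coefficients.} \tag{4.10}\]
To see this, split each of the three arguments into its components. The terms of type $V_1V_1V_1$ and $V_1V_1V_2$ vanish. In every other term, the product of the three eigenvalues of $A$ is at most $s$.

Now insert the second partition of unity $\zeta(A^{-1}x-p')$, $p'\in\Z^n$. For the given $p$ there are $O(s^{n/2}/\det A)$ relevant values of $p'$. For each of them, $x_0=Ap'$ is within $O(s^{1/2})$ of $x_p$. Fix $p'$, and let
\[S(h)=\sum_{x\in\Gamma}w_*(x/s)\,\zeta(s^{-1/2}x-p)\,\zeta(A^{-1}(x-x_0))\,e(hsf(x/s)).\]
In view of the numbers of $p$ and $p'$, $(4.9)$ will follow once we show that
\[\sum_{\sigma s<h\le s}\frac{|S(h)|}h\le\frac{C\det A}s. \tag{4.11}\]

Put $t=h/s$, $Q=f''(x_0/s)$ and $x=x_0+Av$. By Taylor's theorem,
\[hsf(x/s)=hsf(x_0/s)+h\nabla f(x_0/s)\cdot Av+\frac t2\,QAv\cdot Av+t\,\Phi(v).\]
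We claim that every derivative of $\Phi$ is $O(1)$ on the support of $\zeta$. The cubic part of $\Phi$ is $\frac1{6s}f'''(x_0/s)(Av,Av,Av)$. It has bounded coefficients by $(4.10)$, because $f'''(x_0/s)=\mathcal C+O(s^{-1/2})$ and $\|A\|=s^{1/2}$. The rest of $\Phi$ is $s^2$ times a fourth order Taylor remainder of $f$, evaluated at $Av/s$. Its derivatives are $O(1)$ because $\|A/s\|=s^{-1/2}$. This proves the claim.

The cutoff functions in $S(h)$ also have bounded derivatives in $v$, since $\|A\|\le\sigma s$. So, up to a unimodular factor, $S(h)$ is a sum of the form $(4.2)$ with parameter $t=h/s$. The function $\phi_i$ and the vector $\xi_i$ depend on $h$, but $A$, $Q$, $x_0$ and $C_0$ do not.

Next we check $(4.1)$. Since $E_1$ and $E_2$ are spanned by eigenvectors of $Q_p$,
\[Q_pv\cdot v\ge\rho|v|^2,\qquad|Q_pv|^2\le C\,Q_pv\cdot v\qquad(v\in E_1),\]
\[Q_pv\cdot v\ge\sigma|v|^2,\qquad|Q_pv|^2\le\rho\,Q_pv\cdot v\qquad(v\in E_2).\]
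For large $s$ we have $\|Q-Q_p\|\le Cs^{-1/2}\le\sigma/2$. So for $v$ in $E_1$ or in $E_2$,
\[Qv\cdot v\ge\tfrac12\,Q_pv\cdot v,\qquad|(Q-Q_p)v|^2\le\sigma^2|v|^2\le\rho\,Q_pv\cdot v.\]
Hence $Q$ satisfies $(4.1)$ on $V_1$ with $(L,a,b)=(s^{1/2},\rho/2,C)$, and on $V_2$ with $(L,a,b)=(s^{1/4},\sigma/2,C\rho)$.

We use $V_1$ to count the $h$ for which $S(h)$ is large. Let $0<\eta\le C$, and suppose that $|S(h)|$ and $|S(h')|$ are both at least $\eta\det A$, with $h\ne h'$. Lemma 4.3 with $r=9$ gives
\[\eta^{4/9}\le C\Big(\frac{|h-h'|}s+\frac1{\rho|h-h'|}\Big).\]
Thus either $|h-h'|>c\eta^{4/9}s$ or $|h-h'|\le C\eta^{-4/9}\rho^{-1}$. Covering $[0,s]$ by $O(\eta^{-4/9})$ intervals of length $c\eta^{4/9}s$, we obtain
\[\#\{h:\ \sigma s<h\le s,\ |S(h)|\ge\eta\det A\}\le C\eta^{-8/9}\rho^{-1}. \tag{4.12}\]

We use $V_2$ to recover the factor $\rho^{-1}$. Apply Lemma 4.3 with $r=19$, taking $S_1$ to be $S(h)$. For $S_2$ take $t_2=0$, $\xi_2=0$, and a fixed $\phi_2\ge0$ equal to $1$ on $\{|x|\le2\sqrt n\}$. Then $S_2\ge c\det A$, and so
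\[|S(h)|\le C\det A\,\Big(t\rho+\frac1{t\sigma s^{1/2}}\Big)^{19/2}\le C\det A\,(t\rho)^{19/2}. \tag{4.13}\]
The last step holds because $t$ and $\rho$ both exceed $\sigma$, and $\sigma^4\ge s^{-1/2}$.

Finally, let $t_0\in\{1,\frac12,\frac14,\dots\}$, and consider the $h>\sigma s$ with $t_0s/2<h\le t_0s$. Sort them according to the dyadic size $\eta$ of $|S(h)|/\det A$. By $(4.13)$, only $\eta\le C(t_0\rho)^{19/2}$ occur. So $(4.12)$ gives
\[\sum_h|S(h)|\le C\det A\sum_\eta\eta^{1/9}\rho^{-1}\le C\det A\,(t_0\rho)^{19/18}\rho^{-1}\le Ct_0^{19/18}\det A.\]
These $h$ therefore contribute at most $Ct_0^{1/18}s^{-1}\det A$ to the left side of $(4.11)$. Summing over $t_0$ proves $(4.11)$, and with it $(4.9)$ and $(4.7)$. This completes the proof of Theorem 1.1. \qed

\section{References}

\setlength{\parskip}{0.3em}

\noindent [BaWi] F. Barroero, M. Widmer, {\it Counting lattice points and o-minimal structures}, Int. Math. Res. Not. (2014), no. 18, 4932-4957.

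\noindent [BGZZ] S. Basu, S. Guo, R. Zhang, P. Zorin-Kranich, {\it A stationary set method for estimating oscillatory integrals}, arXiv:2103.08844.

\noindent [BeGo] V. Bentkus, F. G\"otze, {\it On the lattice point problem for ellipsoids}, Acta Arith. {\bf 80} (1997), 101-125.

\noindent [Bi] B. J. Birch, {\it Homogeneous forms of odd degree in a large number of variables}, Mathematika {\bf 4} (1957), 102-105.

\noindent [BoIw] E. Bombieri, H. Iwaniec, {\it On the order of $\zeta(\frac12+it)$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) {\bf 13} (1986), 449-472.

\noindent [BCGGT] L. Brandolini, L. Colzani, B. Gariboldi, G. Gigante, G. Travaglini, {\it Discrepancy for convex bodies with isolated flat points}, Rev. Mat. Iberoam. {\bf 36} (2020), 1597-1626.

\noindent [BrNaW] J. Bruna, A. Nagel, S. Wainger, {\it Convex hypersurfaces and Fourier transforms}, Ann. of Math. (2) {\bf 127} (1988), 333-365.

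\noindent [ClMi] R. Cluckers, D. J. Miller, {\it Stability under integration of sums of products of real globally subanalytic functions and their logarithms}, Duke Math. J. {\bf 156} (2011), 311-348.

\noindent [CdV] Y. Colin de Verdi\`ere, {\it Nombre de points entiers dans une famille homoth\'etique de domaines de $\R^n$}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 10} (1977), 559-576.

\noindent [CoLR] G. Comte, J.-M. Lion, J.-P. Rolin, {\it Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. {\bf 44} (2000), 884-888.

\noindent [Da] H. Davenport, {\it On a principle of Lipschitz}, J. London Math. Soc. {\bf 26} (1951), 179-183.

\noindent [DoKa] V. L. Dol'nikov, R. N. Karasev, {\it Dvoretzky type theorems for multivariate polynomials and sections of convex bodies}, Geom. Funct. Anal. {\bf 21} (2011), 301-318.

\noindent [Dr] L. van den Dries, {\it Tame topology and o-minimal structures}, London Math. Soc. Lecture Note Series {\bf 248}, Cambridge University Press, 1998.

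\noindent [DrMi] L. van den Dries, C. Miller, {\it On the real exponential field with restricted analytic functions}, Israel J. Math. {\bf 85} (1994), 19-56.

\noindent [Go] F. G\"otze, {\it Lattice point problems and values of quadratic forms}, Invent. Math. {\bf 157} (2004), 195-226.

\noindent [G1] M. Greenblatt, {\it Fourier transforms of indicator functions, lattice point discrepancy, and the stability of integrals}, arXiv:1810.10507.

\noindent [G2] M. Greenblatt, {\it Convexity, Fourier transforms, and lattice point discrepancy}, arXiv:2402.16636.

\noindent [Gu1] J. Guo, {\it On lattice points in large convex bodies}, Acta Arith. {\bf 151} (2012), 83-108.

\noindent [Gu2] J. Guo, {\it A note on lattice points in certain finite type domains in $\R^d$}, arXiv:1512.05042.

\noindent [Hl] E. Hlawka, {\it \"Uber Integrale auf konvexen K\"orpern I, II}, Monatsh. Math. {\bf 54} (1950), 1-36 and 81-99.

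\noindent [ISaSe] A. Iosevich, E. Sawyer, A. Seeger, {\it Two problems associated with convex finite type domains}, Publ. Mat. {\bf 46} (2002), 153-177.

\noindent [Ke] D. G. Kendall, {\it On the number of lattice points inside a random oval}, Quart. J. Math. Oxford {\bf 19} (1948), 1-26.

\noindent [Kr] E. Kr\"atzel, {\it Lattice points}, Kluwer, Dordrecht, 1988.

\noindent [Mu] W. M\"uller, {\it Lattice points in large convex bodies}, Monatsh. Math. {\bf 128} (1999), 315-330.

\noindent [R] B. Randol, {\it A lattice point problem I, II}, Trans. Amer. Math. Soc. {\bf 121} (1966), 257-268 and {\bf 125} (1966), 101-113.

\noindent [V] J. D. Vaaler, {\it Some extremal functions in Fourier analysis}, Bull. Amer. Math. Soc. {\bf 12} (1985), 183-216.

\noindent [Y] Y. Yomdin, {\it The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. {\bf 264} (1983), 495-515.

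\noindent [YCo] Y. Yomdin, G. Comte, {\it Tame geometry with application in smooth analysis}, Lecture Notes in Math. {\bf 1834}, Springer, 2004.

\end{document}
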